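# Monotone Curves for Real Polynomial Maps.

Claude

*Autonomous unpublished manuscript*

## 1. Introduction.

In the real quadratic family a periodic orbit, once created, is never destroyed. Dawson, Galeeva, Milnor and Tresser [DGMT, §3] asked whether anything of this survives for cubic maps. Does every point of parameter space lie on a curve along which the dynamics only becomes more complicated? As a weak substitute they proposed that the level sets of topological entropy are connected, and this has since been proved in every degree. We answer the original question. The answer is yes, in every degree, even when complexity is measured by the number of periodic orbits of each separate period.

Section 2 describes the parameter space and the orbit counts. Section 3 states the result (Theorem 1) and compares it with earlier work. Section 4 lists the transversality and rigidity theorems which we need. Section 5 studies the algebraic curves, called *edges*, along which just one critical point is free to move. The curves of Theorem 1 are then constructed through successively larger classes of maps,

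$$\text{post-critically finite maps}\ \subset\ \text{settled maps}\ \subset\ \text{arbitrary maps}$$

(Theorems 2, 3 and 4, in Sections 6, 7 and 8).

## 2. The Parameter Space and the Orbit Counts.

Fix a degree $d\ge2$ and a sign. Let $\mathcal C$ be the compact set of real polynomials
$$f(x)=\pm x^d+a_{d-2}x^{d-2}+\cdots+a_0$$
whose critical points are all real and have bounded orbits. The real points with bounded orbit form an interval $I=I_f$, with $f(I)\subset I$ and $f(\partial I)\subset\partial I$. For $d=3$, the set $\mathcal C$ is the parameter triangle of [DGMT], with positively affinely conjugate maps identified. The *Chebyshev polynomial* is the point of $\mathcal C$ whose critical points are simple and whose critical values all lie in $\partial I$.

The *itinerary* of a point records the positions of its iterates relative to the critical points, and stops if a critical point is hit. The *kneading data* of $f$ consist of the multiplicities of the critical points and the itineraries of the critical values. We use the following standard facts about $f\in\mathcal C$. (See [dMvS].)

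**(A)** The map $f$ has negative Schwarzian derivative and no wandering intervals.

**(B)** Every attracting or neutral cycle is real. Unless the cycle contains a critical point, its immediate basin contains a critical point with infinite orbit.

**(C)** A point with eventually periodic itinerary lies in a basin or lands on a cycle. Two distinct points have different itineraries, provided that each is precritical or lies in the Julia set.

**Definition.** Let $P_n(f)$ be the number of real fixed points of $f^{n}$ which are repelling or neutral. A path in $\mathcal C$ is *ascending* if every $P_n$ is non-decreasing along it, and *descending* if every $P_n$ is non-increasing.

There are fewer than $d$ attracting cycles, so the topological entropy is
$$h(f)=\limsup_{n\to\infty}\frac{\log^+P_n(f)}{n}.$$
(Compare [DGMT, §2], [MTh].) Hence entropy is non-decreasing along an ascending path. Each $P_n$ is constant near any map without neutral cycles. The next two lemmas deal with neutral cycles. In the first, all periods are understood to be bounded.

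**Lemma 1.** *Let $z$ be a neutral periodic point of $f\in\mathcal C$. Suppose that a real polynomial $g$ close to $f$ has a repelling periodic point near $z$. Then this point has the same period as $z$. On each side from which $z$ attracts, $g$ has an attracting periodic point near $z$ with multiplier close to $+1$. There are no other periodic points near $z$.*

**Proof.** Let $p$ be the period of $z$. By (A), the function $f^{2p}(x)-x$ vanishes at $z$ either to order two, with one attracting side, or to order three, with two. Hence the locally increasing map $g^{2p}$ has at most two, respectively three, fixed points near $z$. Comparing signs, we find an attracting one on each attracting side of the repelling one. The repelling point is therefore unique, and so is fixed by $g^p$. If $g^p$ reverses orientation, the two attracting points belong to one cycle of period $2p$. ∎

**Lemma 2.** *Let $Y\subset\mathbb R$ be a finite set containing the critical points and the neutral cycles of $f\in\mathcal C$. Arbitrarily close to $f$ there is a normalized real polynomial $g$, together with a copy of $Y$ close to $Y$, with the following properties. The local degrees on $Y$ are unchanged, all equations $f(y)=y'$ with $y,y'\in Y$ persist, and every neutral cycle has become repelling.*

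**Proof.** This is a device of Douady and Hubbard [DH1]. Choose a real polynomial $u$ which vanishes on $Y$, and to high order at the critical points. Prescribe $u'$ along the neutral cycles so that they are repelling for $f+\varepsilon u$, for small $\varepsilon>0$. Interpolate, in a fundamental annulus near infinity, between $f+\varepsilon u$ inside and $f$ outside. Every orbit meets this annulus at most once. Hence the resulting map is conjugate to a real polynomial, by a real quasiconformal map which tends to the identity as $\varepsilon\to0$. ∎

## 3. The Monotone Curve Problem.

**Theorem 1.** *Let $f\in\mathcal C$ have no multiple critical point on its Julia set. Then there is an ascending path in $\mathcal C$ which passes through $f$ and ends at the Chebyshev polynomial. It starts at a map of entropy zero, which is either monotone or equal to $\pm x^d$.*

The hypothesis holds whenever the critical points of $f$ are distinct. It also holds for every cubic map, since a double critical point of a cubic map in $\mathcal C$ lies in a basin. Thus the question of [DGMT] is answered at every point of the parameter triangle.

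**Corollary.** *Any two such maps with entropy $\ge h_0$ can be joined in $\mathcal C$ by a path on which $h\ge h_0$. The same holds with both inequalities reversed.*

For the first statement, go up to the Chebyshev polynomial. For the second, go down. A monotone map can be joined to $\pm x^d$ through monotone maps, by rescaling $I$ to $[0,1]$ and moving the critical values linearly. (Compare [DGMT, §2].)

If two closed connected sets cover a disk, their intersection is connected. So for $d=3$ the Corollary contains the Monotonicity Conjecture of [DGMT].

For $d=2$, Theorem 1 is the classical monotonicity theorem of Sullivan, Douady and Hubbard, and Milnor and Thurston. (See [MTh], [dMvS], [Ts].) Connectedness of the level sets of entropy was proved by Milnor and Tresser [MTr] for $d=3$, and by Bruin and van Strien [BvS1] for all $d$. (See also [K].) These proofs produce connected sets rather than paths, and the level sets need not be locally connected [BvS2]. The obvious candidates for monotone curves fail. Entropy is not a monotone function of a single critical value [BvS2], and smooth curves are expected to destroy orbits as well as create them [DGKKY].

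The closest earlier results concern special curves. Kneading data vary monotonically along half-bones of the cubic family [DGMT], [MTr]. More generally, Levin, Shen and van Strien [LSS2] showed that critical relations unfold in a consistent direction along any curve on which all critical points but one satisfy a relation. There are only countably many such curves. Our task is to assemble them into paths, and to reach the maps which lie on none of them.

**Remark.** We do not claim that the path is smooth or injective. It may retrace an arc on which every $P_n$ is constant, and it may pass through maps with multiple critical points. We do not treat maps $f$ with a multiple critical point on the Julia set.

## 4. Transversality and Rigidity.

The normalized real polynomials whose distinct critical points $c_1<\cdots<c_\nu$ have prescribed multiplicities form a manifold, called a *stratum*. The critical values $v_1,\dots,v_\nu$ are local coordinates on it.

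We say that the critical point $c_j$ of $g$ satisfies a *relation* if either

**(a)** $g^{q}(c_j)=c_k$ for some $k$, or

**(b)** $g^{q}(c_j)=g^{l}(c_j)$ with $1\le l<q$, the resulting cycle being repelling.

Here the *length* $q\ge1$ is minimal, and the intermediate iterates are not critical. For nearby maps, let $R_j$ be the difference of the two sides, divided by $Dg^{q-1}(v_j)$. There is a unique point $p_j$ near $v_j$ which continues the precritical or preperiodic point $v_j$, and $R_j$ is a positive multiple of $v_j-p_j$. A map is *post-critically finite* exactly when every critical point satisfies a relation.

**Transversality Theorem.** *The differentials $dR_j$ of the relations satisfied by $g$ are linearly independent* [LSS1]. *If $g$ is post-critically finite, then $\det(\partial R_j/\partial v_k)>0$* [LSS2, Main Theorem and Appendix C].

**Thurston's Theorem.** *A post-critically finite map in $\mathcal C$ is determined by its kneading data* [DH2].

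**Rigidity Theorem.** *Let $f,g\in\mathcal C$ have no multiple critical points on their Julia sets, and let their critical points correspond in order. Suppose that there is a conformal conjugacy, increasing on the real axis and respecting this correspondence, between the unions of the bounded Fatou components which meet critical orbits. Suppose also that the remaining critical values have the same itineraries. Then $f=g$.*

This is a standard consequence of the following results. (Compare [BvS1, §3].) The two interval maps are topologically conjugate [dMvS, Chapter II]. They are therefore quasisymmetrically conjugate, by Kozlovski, Shen and van Strien [KSS] and, allowing parabolic cycles and odd orders, by Clark and van Strien [CvS]. The pull-back argument then gives a quasiconformal conjugacy which is conformal on the Fatou set. Finally, the Julia set carries no invariant line field [Sh]. For this last step, multiple critical points in the Fatou set can first be split by surgery.

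**Definition.** A critical point is *aperiodic* if the itinerary of its value is infinite and not eventually periodic. A map in $\mathcal C$ is *settled* if every critical point satisfies a relation or is aperiodic, and no multiple critical point lies on the Julia set.

By (B), a settled map has no neutral cycles, and its critical orbits in the Fatou set are finite. Using Böttcher coordinates in the Rigidity Theorem, we see that **a settled map is determined by its kneading data.**

## 5. Edges.

Consider a map for which every critical point satisfies a relation, except possibly one turning point $c_i$. Its *marked set* $X$ consists of $\partial I$, the critical points, and the finite orbit segments which occur in the relations for $j\ne i$. Thus $X\smallsetminus\{c_i\}$ maps into $X$. The intervals between consecutive marked points are called *gaps*.

**Definition.** An *edge* $E$ is a connected component of the set of maps in the stratum which carry a marked set with this same ordering and this same dynamics, every non-critical marked cycle being repelling. We call $c_i$ the *free* critical point. Its orbit is allowed to escape.

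By transversality, $E$ is a smooth semi-algebraic curve. In particular, a bounded branch of $E$ either closes up or converges.

Let *outward* mean to the right if $c_i$ is a local maximum, and to the left if it is a local minimum. The cofactors of the rows $dR_j$, $j\ne i$, form a nowhere zero tangent field along $E$. At a post-critically finite point of $E$, the value of $dR_i$ on this field is the determinant in the Transversality Theorem. So, as in [LSS2], there is a well defined *upward* direction along $E$ with the following property.

**(∗)** *As we move upward through a post-critically finite point of $E$, the critical value $v_i$ crosses $p_i$ transversally, in the outward direction.*

**Lemma 3.** *Let $g_t\to g_*$ be real polynomials carrying finite sets $X_t$ with a fixed ordering. Suppose that $g_t$ maps the non-critical points of $X_t$ into $X_t$ by a fixed rule. Suppose also that some gap of $X_t$ collapses to a point, and that the image of each collapsing gap contains a gap. Then some cycle in $X_t$ converges to a neutral cycle.*

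**Proof.** A gap contained in the image of a collapsing gap also collapses. So, along a subsequence, there is a cycle of $p$ collapsing gaps, each covering the next. They converge to a periodic orbit of $g_*$ on which $|Dg_*^p|\ge1$. This orbit contains no critical point. Hence the points of $X_t$ which converge to it are mapped injectively among themselves, and are all periodic. At least two of them have the same limit, so the limit is neutral. ∎

In particular, if a branch of $E\cap\mathcal C$ converges to a map $g_*\notin E$, then one of two things happens.

**(N)** A marked cycle becomes neutral.

**(M)** The point $c_i$ merges with an adjacent marked point. In this case $g_*$ is post-critically finite.

**Lemma 4.** *Let $g\in E$ have an attracting cycle with multiplier in $(0,1)$. Then $g$ lies on an open subarc of $E$ along which this multiplier decreases from $1$ to $0$ as we move upward. The upper endpoint belongs to $E$, and there $c_i$ is periodic.*

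We call such an arc a *window*.

**Proof.** Following relations from any other critical point, we reach either a marked cycle or $c_i$. By (B), it follows that $c_i$ lies in the immediate basin. Let $U$ be the component of the real immediate basin containing $c_i$, let $z\in U$ be the periodic point, and let $F:U\to U$ be the return map. Every marked point of $U$ other than $c_i$, and every critical point of $F$ other than $c_i$, is mapped to $c_i$ by some positive iterate.

We claim that *no point of $U$ is mapped to $c_i$ by a positive iterate.* A critical point of $F$ which is nearest to $z$ on one side converges monotonically to $z$, so it must be $c_i$ itself. Say $c_i<z$. Then $c_i$ is a local minimum, $F$ is increasing to the right of $c_i$, and $F(c_i)>c_i$. A next critical point to the left would have image greater than $F(c_i)$, so its orbit could never reach $c_i$. Thus there is none, and $F>c_i$ throughout $U$. This proves the claim. It follows that $c_i$ is the only marked point in $U$.

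The usual quasiconformal deformation of the multiplier gives a continuous family $g_\lambda$, $0<\lambda<1$, of real polynomials conjugate to $g$. It sweeps out an open subarc of $E$. Let $g_*$ be the limit as $\lambda\to0$. The limiting cycle contains a critical point, and hence, following relations, contains $c_i$. So $g_*$ is post-critically finite, which excludes (N). A fixed neighborhood of $c_i$ lies in $U$ for small $\lambda$, which excludes (M). Thus $g_*\in E$.

Suppose that the arc lay above $g_*$. By (∗), the value $v_i$ would be outward from $p_i$. Some point of $U$ would then map to $p_i$, then to a critical point, and eventually to $c_i$. This contradicts the claim. ∎

**Lemma 5.** *Every $P_n$ is non-decreasing as we move upward along $E\cap\mathcal C$. If a repelling cycle converges to a neutral cycle along a branch of $E\cap\mathcal C$, then we are moving downward inside a window.*

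**Proof.** In the situation of the second statement, Lemma 1 gives an attracting cycle whose multiplier tends to $+1$. Now apply Lemma 4.

For the first statement, let $g\in E$ have a neutral cycle. By (B) it has only one. Lemma 2 gives maps of $E$ arbitrarily close to $g$ for which this cycle is repelling. These maps lie in windows, so they have no neutral cycle. Therefore the semi-algebraic set of maps in $E$ with a neutral cycle of given period is finite.

By the second statement, no repelling point lies near the neutral cycle for maps just below $g$. So the maps given by Lemma 2 lie above $g$. By Lemma 1, $P_n$ has the same value just above $g$ as at $g$, and no larger value just below. At all other parameters $P_n$ is locally constant. ∎

## 6. Raising and Lowering Critical Values.

Throughout this section $g\in\mathcal C$ is post-critically finite. Let $X'$ be the union of $\partial I$ and all of its critical orbits. Each turning point $c_i$ determines an edge through $g$, with $c_i$ free.

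**Lemma 6.** *If $v_i\notin\partial I$, then the upward branch of this edge stays in $\mathcal C$ until it reaches a point of the edge where $v_i\in\partial I$.*

**Proof.** Continue the points of $X'$ along the branch, preserving all equations $g(x)=x'$ with $x\ne c_i$. The old critical value continues as $p_i$. Proceed as long as these points are distinct, their non-critical cycles are repelling, and $v_i$ lies strictly between $p_i$ and $\partial I$ on the outward side. By (∗) this is so at first.

We cannot return to $g$, since by (C) we would then have $v_i=p_i$. So we reach a limit where one of the conditions fails. By Lemma 5, no cycle becomes neutral. Since $v_i$ is outward from $p_i$, the image of every gap of $X'$ still covers the gaps which it covered for $g$. So by Lemma 3 no gap collapses. By (∗), the value $v_i$ cannot come back to $p_i$ from the outward side. The remaining possibility is that $v_i$ reaches $\partial I$. ∎

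**Lemma 7.** *Let $c$ be a critical point of multiplicity $\mu\ge2$, with $g(c)\notin\partial I$. Then an ascending path leads from $g$ to a post-critically finite map in which $c$ has split into two critical points, one of multiplicity $\mu-1$ and one simple. No two points of $X'$ collide along the way.*

**Proof.** In the derivative replace the factor $(x-c)^\mu$ by $(x-c')^{\mu-1}(x-c'')$. Impose all the relations of $g$, with $c'$ in place of $c$. By transversality within the stratum $c'=c''$, the solutions near $g$ form a smooth curve parametrized by $c''-c'$. The half with $c''>c'$ is the beginning of an edge $E$ with free critical point $c''$. Follow it away from $g$, stopping if the value $v''$ of $c''$ reaches $\partial I$.

Suppose that we are never stopped and that no marked cycle becomes neutral. The image of each gap of $X'$ covers a gap, so by Lemma 3 no points of $X'$ collide. Let $x$ be the point of $X'$ following $c'$. The images of $c''$ and $x$ lie on opposite sides of the image of $c'$, so $c''$ cannot merge with $x$. If $c''$ merged with $c'$, the limit would be $g$ by Thurston's Theorem. The edge would then return to $g$ along the half-branch by which it left, which is impossible.

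So either $v''$ reaches $\partial I$, or by Lemma 5 we pass through a window. In both cases we meet a post-critically finite map $g'\in E$. The direction from $g'$ toward $g$ cannot be upward. This follows from (∗) if $v''\in\partial I$ at $g'$, and from Lemma 6 otherwise. Hence the arc from $g$ to $g'$ is ascending. ∎

**Lemma 8.** *The downward branch from $g$ stays in $\mathcal C$, and ends with (N) or (M).*

**Proof.** By (∗), the value $v_i$ cannot leave $I$ as we move downward. By Lemma 6 and (∗), the upward branch does leave $\mathcal C$. So the edge is not a closed loop, and the downward branch converges to a map outside the edge. ∎

**Theorem 2.** *The conclusion of Theorem 1 holds if $f$ is post-critically finite.*

**Proof.** *Going up.* The multiple critical points of $f$ lie in the Fatou set, so their values are not in $\partial I$. This remains true under the moves of Lemma 7. Apply that lemma until all critical points are simple. Then use Lemma 6 to raise the critical values to $\partial I$, one at a time. We arrive at the Chebyshev polynomial.

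*Going down, first stage.* We remove the relations of type (b), keeping the property that every critical point of type (b) is simple. Free such a point $c_i$ and move downward. If its orbit hits a critical point at some parameter, stop there.

Otherwise the itinerary of $v_i$ is constant and we meet no window, so the branch ends with (M). Say $c_i$ merges with $x$. By (C), the images of $c_i$ and $x$ have different itineraries. At the first place where these differ, the two iterates are separated by a critical point, or one of them is critical. So in the limit $c_i$ is of type (a). For the same reason, any critical points which merge produce a point of type (a). Points of type (a) remain of type (a). In every case the number of points of type (b) has decreased, so this stage terminates.

*Going down, second stage.* Now all relations are of type (a). Suppose that there is a turning point $c_i$ and at least one other critical point. Follow the edge of $c_i$ down to its end $g_*$.

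We claim that no boundary cycle becomes neutral, and that $c_i$ does not merge with an endpoint of $I$. In either event there would be an endpoint $e$, with nearest critical point $c$, such that no forward image of $[e,c]$ under $g_*$ contains a critical point. (In the neutral case, take the critical point of the immediate basin which is nearest to the cycle, and map it forward to a critical point of $g_*$.) This $c$ is not of type (a), so it is $c_i$. Since $c_i$ is a turning point, the value of the next critical point lies in $g_*([e,c_i])$. Its orbit then never hits a critical point, a contradiction.

So the branch ends with (M). The map $g_*$ again has only relations of type (a), and its set $X'$ is smaller. After finitely many such moves, either no turning point is left and the map is monotone, or the map is $\pm x^d+a$ with $d$ even. In the latter case the downward branch ends where the boundary fixed point becomes neutral. By Lemma 5 it passes through the upper end of the corresponding window, which is $\pm x^d$. We stop there.

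All of these arcs are monotone by Lemma 5. Their endpoints are post-critically finite, so each $P_n$ is locally constant there. ∎

## 7. Settled Maps.

**Theorem 3.** *The conclusion of Theorem 1 holds if $f$ is settled.*

**Proof.** Let $A$ be the set of indices of the aperiodic critical points. These points are simple. By Theorem 2 we may assume $A\neq\emptyset$. The relations of $f$ define a submanifold $\Sigma$ of its stratum, of dimension $\#A$. Choose a small compact semi-algebraic neighborhood $V\subset\mathcal C$ of $f$ in $\Sigma$. We take it so small that the points of $\partial I$, the critical points, and the orbit segments in the relations of $f$ keep their order, the repelling cycles among them stay repelling, and $v_j\notin\partial I$ for $j\in A$.

The critical points cut the line into intervals. Let $W_m$ be the set of $g\in V$ such that, for $j\in A$ and $1\le n\le m$, the point $g^n(c_j)$ lies in the closure of the interval corresponding to the one which contains $f^n(c_j)$. Let $D_m$ be the component of $f$ in $W_m$. These are nested compact sets.

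*Step 1. The sets $D_m$ shrink to $f$.* Let $g$ lie in every $W_m$. For each $j\in A$, the itinerary of $v_j$ under $g$ is either finite or the same as under $f$. So $g$ is settled, and there are only countably many possibilities for its kneading data. Hence the continuum $\bigcap D_m$ is countable, and must be a single point.

From now on $m$ is so large that $D_m$ lies in the interior of $V$. By a *vertex* we mean a map in $V$ for which every $c_j$ with $j\in A$ satisfies a relation of type (a). Its *weight* is the sum of the lengths of these relations.

*Step 2. Each $D_m$ contains a vertex.* Choose $g\in D_m$ with as many relations of type (a) as possible and, subject to this, with the least total length. Let $M$ be the component of $g$ in the set of maps in $D_m$ with these same relations. By the choice of $g$, the set $M$ is closed. It is also open in the manifold defined by these relations and those of $f$. Thus $M$ is a compact connected manifold on which the kneading data are constant. If $g$ is not a vertex, then $M$ has positive dimension.

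We show that every map in $M$ is settled, which is then a contradiction. If some map in $M$ is not settled, it has a neutral cycle, or an infinite critical orbit in an attracting basin. By Lemmas 1 and 2 we may assume the latter. Deform this map quasiconformally. If the cycle has non-zero multiplier, let the multiplier tend to $0$. If it is superattracting, stretch the Böttcher coordinate so that the infinite critical orbit approaches the cycle. The deformed maps stay in $M$. But any limit satisfies a new relation of type (a), which is impossible in $M$.

*Step 3. Every vertex in $D_m$ can be joined, by an ascending path in $D_m$, to a vertex whose relations for $j\in A$ all have length $\le m$. The same holds with a descending path.*

Suppose that the relation of $c_j$, $j\in A$, has length greater than $m$. Free $c_j$ and move along its edge in the required direction. The other critical orbits run through marked points until they reach $c_j$, and then follow $c_j$. So we stay in $D_m$ as long as none of the first $m$ iterates of $c_j$ is critical. If one of them becomes critical, we have reached a vertex of smaller weight.

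Otherwise the whole branch lies in $D_m$. By Lemmas 6 and 8 and the choice of $V$, it must end with (M). Moreover, $c_j$ merges with an intermediate point in the relation of some $c_l$ with $l\in A$. The new lengths for $c_l$ and $c_j$ add up to at most the old length for $c_l$, and no other length increases. Again we have reached a vertex of smaller weight. So the process terminates.

*Step 4.* Let $\mathcal V_m$ be the set of vertices in $D_m$ whose relations for $j\in A$ have length $\le m$. It is non-empty by Steps 2 and 3, and finite by Thurston's Theorem. Step 3 joins each point of $\mathcal V_{m+1}$ to some point of $\mathcal V_m$ by an ascending path in $D_m$.

An inverse limit of non-empty finite sets is non-empty. So there is a sequence $g_m\in\mathcal V_m$, with an ascending path in $D_m$ from $g_{m+1}$ to $g_m$ for every large $m$. By Step 1 these paths fit together into a continuous path starting at $f$. It is ascending at $f$ also, since $f$ has no neutral cycles.

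A descending path from $f$ is obtained in the same way. Both paths end at post-critically finite maps whose multiple critical points lie in the Fatou set. Theorem 2 completes them. ∎

## 8. Basins, and the Proof of Theorem 1.

It remains to deal with infinite critical orbits in attracting or parabolic basins.

**Theorem 4.** *Any map $f$ satisfying the hypothesis of Theorem 1 can be joined to a settled map by a path in $\mathcal C$ along which every $P_n$ is constant.*

We use Blaschke models, following [Mc], [M] and [BvS1, §3]. Let $U_1,\dots,U_N$ be the bounded Fatou components which meet critical orbits. Each meets $\mathbb R$ in an interval. Uniformize them by Riemann maps which are real and increasing on $(-1,1)$. Then $f$ becomes a collection $B_f$ of real Blaschke products, each mapping one disk to another.

By a *model* we mean any such collection with the same degrees and the same values at $\pm1$, and with only real critical points. It is *hyperbolic* if each cycle of disks contains an attracting cycle.

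There is a path of models $B_t$, $0\le t\le1$, with $B_1=B_f$, which is hyperbolic for $t<1$, and such that $B_0$ consists of maps $\pm z^k$. To construct it, first take each parabolic cycle of disks. Compose one of its products with a small real automorphism which pushes away from the parabolic boundary point. This creates an attracting point.

Next change coordinates continuously so that the attracting points lie at $0$. In the non-periodic disks arrange that $0$ is a critical point if there is one, and that $0\mapsto0$ otherwise. Finally multiply all critical values by a factor decreasing from $1$ to $0$, keeping these normalizations. This is possible because a real Blaschke product with real critical points is determined, continuously and up to an automorphism of its source, by its critical values.

Now apply Lemma 2 to get maps $g_m\to f$ in $\mathcal C$. We include in $Y$ the set $\partial I$ and the endpoints of the intervals $U_k\cap\mathbb R$. We also include, for each non-aperiodic critical point in the Julia set, its orbit up to the first critical hit or repetition. By Lemma 1, for fixed $n$ and large $m$,
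$$P_n(g_m)=P_n(f).\tag{1}$$
For large $m$ the continued endpoints bound the real traces of attracting Fatou components of $g_m$. These contain the same critical points as the $U_k$, and we call them the *model components*. Any other attracting cycle of $g_m$ has period tending to infinity with $m$.

The surgery of [Mc] and [M] replaces the dynamics on the model components by any hyperbolic model $B$. It produces a map $g_m[B]\in\mathcal C$, and a real quasiconformal homeomorphism which conjugates $g_m$ to $g_m[B]$ outside compact subsets of these components.

**Lemma 9.** *Let $m\to\infty$ along any sequence, and let $B^{(m)}$ be hyperbolic models converging to $B$. Assume that $B$ is hyperbolic or equal to $B_f$. Then $g_m[B^{(m)}]$ converges to a map $f[B]$ which depends only on $B$. This map has model $B$, and its remaining critical points are simple and have the same itineraries as those of $f$. Furthermore $f[B_f]=f$.*

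**Proof.** Write $\tilde g_m=g_m[B^{(m)}]$, and let $g$ be any limit point. We may assume that the Riemann maps $\phi_m$ of the model components converge.

No limit $\phi$ is constant. Otherwise the limits would be constant on a whole cycle of disks, and $g$ would have a periodic critical point there. A fixed neighborhood of this point would lie in a model component of $\tilde g_m$, contradicting $\phi_m'(0)\to0$.

So the limits are univalent, and conjugate $B$ to $g$. Their images are entire Fatou components. Indeed, $g$ maps the images properly onto one another, so it suffices to check that each periodic image absorbs all orbits of the Fatou component containing it. This is clear if it contains an attracting point. In the parabolic case its orbit space is a cylinder $\mathbb C/\mathbb Z$. Such a cylinder can embed in the orbit space of a basin only if that basin is parabolic and the embedding is onto.

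Call a critical point *outer* if, for $f$, it lies in the Julia set. We make three observations.

(i) *No outer critical orbit of $g$ enters a model component.* Otherwise it would do so, after a bounded number of steps, for $\tilde g_m$ and hence for $g_m$. This is false for large $m$, by the choice of $Y$.

(ii) *No outer critical point of $g$ is periodic.* Otherwise $\tilde g_m$, and hence $g_m$, would have an attracting cycle of bounded period outside the model components.

(iii) *Two points on outer critical orbits which are distinct for $f$ are distinct for $g$.* Let $J$ be the interval between them for $f$. If they coincide for $g$, then each forward image of the corresponding interval for $\tilde g_m$ shrinks to a point.

Suppose that $J$ meets a basin. Then it contains a whole component of the real basin, so some image of $J$ contains a critical point lying in one of the $U_k$. The same is true for $g_m$ and for $\tilde g_m$, and in the limit this contradicts (i).

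Suppose instead that $J$ meets no basin. By (A), infinitely many images of $J$ contain critical points in their interiors. Two of these images contain the same outer critical point. Again this persists for $g_m$ and $\tilde g_m$, and in the limit it contradicts (ii).

It follows that the outer critical points of $g$ are simple, lie in the Julia set, and have the same itineraries as for $f$. The Rigidity Theorem now shows that $g$ is determined by $B$, and that $g=f$ when $B=B_f$. ∎

**Proof of Theorem 4.** By Lemma 9 and a diagonal argument, the path $t\mapsto f[B_t]$ is continuous on $[0,1]$. It ends at $f$, and $f[B_0]$ is settled. For $t<1$ the map $f[B_t]$ has no neutral cycle, by (B). Hence for large $m$, using (1),
$$P_n(f[B_t])=P_n(g_m[B_t])=P_n(g_m)=P_n(f).\qquad ∎$$

**Proof of Theorem 1.** Join $f$ to a settled map $f_0$ by Theorem 4. By Theorem 3 there is an ascending path through $f_0$ with the required endpoints. Follow it up to $f_0$, go to $f$ and back along the path of Theorem 4, and continue to the Chebyshev polynomial. Every $P_n$ is non-decreasing throughout. ∎
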